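\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\Kk}{\mathcal K}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ev}{\operatorname{ev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\begin{document}

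\title{A gap in bend-and-break for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ff$ be a foliation of rank $r$ on a normal projective variety. We prove that the bend-and-break inequality for rational curves tangent to $\Ff$ holds with the constant $r$ in place of $r+1$, unless $\Ff$ is birationally a fibration with fiber $\PP^r$. The constant $r$ is optimal and the exception is necessary. For Fano foliations the only exception is the tangent sheaf of $\PP^n$. The main step characterizes $\PP^n$ among singular Fano varieties using only the rational curves through a very general point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\mathbb C$. Reduction modulo a prime appears in one proof, that of Lemma~\ref{lem:lines}.

\subsection{Bend-and-break bounds}

Let $C$ be a curve in the smooth locus of a projective $n$-fold $X$ with $K_X\cdot C<0$, and let $H$ be nef. Building on~\cite{Mor79}, Miyaoka and Mori~\cite{MM86} found a rational curve $\Sigma$ through each point of $C$ with
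\[
H\cdot\Sigma\;\le\;c\,\frac{H\cdot C}{-K_X\cdot C}
\]
and $c=2n$. Jovinelly--Lehmann--Riedl~\cite{JLR25} lowered $c$ to $n+1$, the value forced by the lines in $\PP^n$.

In related problems, projective space is separated from all other varieties by a gap. By Cho--Miyaoka--Shepherd-Barron~\cite{CMSB02} (see also~\cite{Keb02}), a uniruled manifold is $\PP^n$ if all rational curves through a general point have anticanonical degree greater than $n$. In the singular setting, Fujino--Jovinelly--Lehmann--Riedl~\cite{FJLR26} characterize $\PP^n$ by the length of an extremal ray. A hypothesis on the length constrains every curve in the ray. A failure of the inequality above at a general point constrains only the curves through that point, and on a singular variety the other curves may have very small degree.

\subsection{The gap for foliations}

For a foliation $\Ff$ of rank $r$, one replaces $K_X$ by $K_\Ff$ and asks that $\Sigma$ be tangent to $\Ff$. After Miyaoka's work~\cite{Miy87}, the constant $2n$ was obtained by Shepherd-Barron~\cite{SB92}, the constant $2r$ by Bogomolov--McQuillan~\cite{BM16}, and the constant $r+1$ by Liu--Sun--Jiang~\cite{LSJ26}. The last paper also observes that a trivial $\PP^r$-bundle requires $r+1$. We show that, up to birational equivalence, fibrations with fiber $\PP^r$ are the only foliations that require more than $r$.

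\begin{thm}[Main theorem]\label{thm:main}
Let $\Ff$ be a foliation of rank $r$ on a normal projective variety $X$ of dimension $n$, and let $H$ be a nef Cartier divisor. Let $C$ be a general complete intersection of $n-1$ ample divisors of large degree. Assume $K_\Ff\cdot C<0$ and put
\[
\lambda=\frac{H\cdot C}{-K_\Ff\cdot C}.
\]
Then at least one of the following holds.
\begin{enumerate}[\rm(1)]
\item A general point of $C$ lies on a rational curve $\Sigma$ tangent to $\Ff$ with
\[
H\cdot\Sigma\;\le\;r\lambda .
\]
\item There are a birational map $X\dashrightarrow X'$ and a fibration $X'\to Z'$ with general fiber $\PP^r$ that induces $\Ff$. Moreover, the strict transform $\Sigma\subset X$ of a general line in a general fiber satisfies $H\cdot\Sigma\le(r+1)\lambda$.
\end{enumerate}
If $X$ is smooth, then $C$ may be replaced by any movable class $\alpha$ with $K_\Ff\cdot\alpha<0$; in that case {\rm(1)} refers to a general point of $X$.
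\end{thm}

Either alternative implies the bound of~\cite[Theorem~1.1]{LSJ26}. The constant $r$ applies, for instance, to every foliation that is not algebraically integrable, and to every foliation whose general leaf is algebraic but not rational. Nothing is assumed about the singularities of $\Ff$.

When $H=-K_\Ff$, a single exception remains.

\begin{thm}\label{thm:fano}
Let $\Ff$ be a foliation of rank $r$ on a normal projective variety $X$ of dimension $n$, with $-K_\Ff$ $\QQ$-Cartier and ample. Unless $(X,\Ff)\simeq(\PP^n,T_{\PP^n})$, a general point of $X$ lies on a rational curve $\Sigma$ tangent to $\Ff$ with $-K_\Ff\cdot\Sigma\le r$.
\end{thm}

Thus alternative (1) always holds if $r<n$ and $X$ is $\QQ$-factorial of Picard number one. The linear projection $\PP^n\dashrightarrow\PP^{n-r}$ attains the bound. Theorem~\ref{thm:fano} strengthens the bound of Araujo--Druel--Kov\'acs~\cite{ADK08} on the index of a Fano foliation. For $\Ff=T_X$ it extends the theorem of~\cite{CMSB02} quoted above to all normal $\QQ$-Gorenstein Fano varieties.

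\begin{rem}[Optimality]\label{rem:opt}
Let $r\ge2$.

(a) \emph{The constant $r$ cannot be lowered.} Let $X=P\times S$ with $S$ an abelian variety. Take either $P=\PP^{r-1}$ and $\Ff$ the preimage of a linear foliation of rank one on $S$, or $P$ a smooth $r$-dimensional quadric and $\Ff=T_{X/S}$. In both cases $-K_\Ff=r\xi$, where $\xi$ is the hyperplane class of $P$. Let $H=m\xi+\eta$ with $\eta$ ample on $S$. Every rational curve has $H$-degree at least $m$, while $r\lambda/m\to1$ as $m\to\infty$. Alternative (2) fails for $m\gg0$: in the first case the leaves are not rational, and in the second a curve joining two general points of a leaf has degree at least $2m$.

(b) \emph{Every $\PP^r$-fibration is an exception on some model.} Let $X\to Z$ have general fiber $\PP^r$, with $X$ smooth. Take $H$ ample and $\alpha$ the class of a line in a fiber. Then every curve in a general fiber has degree at least $(r+1)\lambda$.

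(c) \emph{The birational map in {\rm(2)} is needed.} Let $X$ be the blow-up of a point of $\PP^r$, with hyperplane class $\xi$ and exceptional divisor $E$. Take $\Ff=T_X$, $H=m\xi-E$, and $C$ proportional to $H^{r-1}$. Curves not contained in $E$ have degree at least $m-1$, while $\lambda/m\to1/(r+1)$. So (1) fails for $m\gg0$.
\end{rem}

We do not classify the foliations for which the constant $r$ is sharp.

\subsection{Strategy of the proof}

The argument has four steps.

\smallskip\noindent\textit{Step 1: Reduction to terminal Fano varieties.}
As in~\cite{LSJ26}, we start from the algebraicity theorem of Campana--P\u aun. Positivity of relative canonical divisors and the minimal model program then reduce the problem to the following statement: a terminal Fano $n$-fold $Y$ is $\PP^n$ if all rational curves through a very general point have anticanonical degree greater than $n$.

\smallskip\noindent\textit{Step 2: The degree of a bubble.}
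Suppose that curves in the smooth locus of such a $Y$ degenerate, that a tree of rational curves breaks off through a fixed very general point, and that the remaining curve meets the smooth locus. We prove that the tree has degree at least $n+1$, and that $Y_{\rm reg}$ contains a very free rational curve of degree exactly $n+1$. This is the main new ingredient. We count the moduli of the \emph{remaining} curve in a space of quasi-maps, after attaching teeth as in~\cite{KMM92}. The recent work~\cite{JLR26} estimates instead the moduli of the curve that breaks off.

\smallskip\noindent\textit{Step 3: An unsplit family.}
If the curves of degree $n+1$ through a very general point could split, the negativity lemma would provide a splitting to which Step~2 applies. Its bubble would be too small.

\smallskip\noindent\textit{Step 4: Projective space.}
Following the method of~\cite{CMSB02,Keb02}, we deduce that $Y=\PP^n/G$. Orbits of one-parameter subgroups show that $G$ is trivial.

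\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:red} contains Step~1, Section~\ref{sec:bubble} contains Step~2, and Section~\ref{sec:Pn} contains Steps~3 and~4. Theorems~\ref{thm:main} and~\ref{thm:fano} are proved in Section~\ref{sec:proof}.

\section{Notation, conventions, and preliminaries}\label{sec:prelim}

\subsection{Conventions}

We follow~\cite{KM98} for the minimal model program and~\cite{Kol96} for rational curves. A \emph{fibration} is a surjective morphism of normal projective varieties with connected fibers. A curve class on a smooth projective variety is \emph{movable} if it is nonnegative on all effective divisors. An \emph{arc} is a morphism from a smooth pointed curve $(\Delta,0)$, which we shrink around $0$ as needed. For a morphism $f$ from a complete curve we write $D\cdot f=\deg f^*D$.

Let $W$ be a smooth projective $n$-fold. Every rational curve through a very general point is free. Given $x\in W$, every rational curve through $x$ and a very general second point is very free~\cite[II.3.11]{Kol96}. A very free curve has anticanonical degree at least $n+1$. If $W$ is rationally connected, then every point lies on a very free curve~\cite[IV.3.9]{Kol96}. These curves can be chosen of bounded degree, because evaluation maps are open. A resolution of a klt Fano variety is rationally connected~\cite{Zha06}.

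\subsection{Foliations}

A \emph{foliation} on a normal variety $X$ is a saturated subsheaf $\Ff\subset T_X$ closed under the Lie bracket, and $K_\Ff=-c_1(\Ff)$. A subvariety is \emph{tangent} to $\Ff$ if, at its general point, $X$ and $\Ff$ are regular and its tangent space lies in $\Ff$. We use two known theorems.

\begin{thm}[Campana--P\u aun]\label{thm:CP}
Let $\Ff$ be a foliation on a smooth projective variety and let $\alpha$ be a movable class with $K_\Ff\cdot\alpha<0$. Then there is an algebraically integrable foliation $0\ne\Gg\subset\Ff$ with $K_\Gg\cdot\alpha\le K_\Ff\cdot\alpha$.
\end{thm}

Here $\Gg$ is the part of the Harder--Narasimhan filtration of $\Ff$ with positive slopes. It is closed under the bracket for slope reasons, and it is algebraically integrable by~\cite[Theorem~1.1]{CP19}.

\begin{thm}[{\cite[Proposition~4.1]{Dru17}; see also~\cite[\S3]{CP19}}]\label{thm:pos}
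Let $Y\to Z$ be a fibration of smooth projective varieties, with general fiber $L$ and induced foliation $\Gg$. Let $B\ge0$ be a $\QQ$-divisor such that $(Y,B)$ is klt and $\kappa(L,K_L+B|_L)\ge0$. Then $K_\Gg+B$ is pseudo-effective.
\end{thm}

\subsection{Bubbles}

Let $\Ss\to(\Delta,0)$ be a flat projective family of nodal curves. Let $f\colon\Ss\dashrightarrow W$ be a rational map to a projective variety, whose indeterminacy locus is a finite set of smooth points of $\Ss_0$. It induces morphisms $f_t\colon\Ss_t\to W$ for all $t$, including $t=0$.

Resolve $f$ by point blow-ups $\nu\colon\widetilde\Ss\to\Ss$, obtaining $\tilde f\colon\widetilde\Ss\to W$. The \emph{bubble} $T_z$ at an indeterminacy point $z$ is the pushforward by $\tilde f$ of the part of $\nu^*\Ss_0$ lying over $z$. It is a nonzero effective cycle of rational curves with connected support. This support contains $f_0(z)$, as well as the limit of $f$ along any section through $z$. Numerically, $[f_t]=[f_0]+\sum_zT_z$.

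If an effective Cartier divisor $G$ on $W$ contains the image of no component of $\Ss_0$, then
\begin{equation}\label{eq:limit}
\lim_{t\to0}f_t^*G\;=\;f_0^*G+\sum_z(G\cdot T_z)\,z .
\end{equation}
Indeed, write $\tilde f^*G=\nu^*G'-N$ with $N$ exceptional. The left side is $G'|_{\Ss_0}$. If $N_z$ is the part of $N$ over $z$, then its intersection with the strict transform of $\Ss_0$ equals $G\cdot T_z$, because exceptional curves are orthogonal to $\nu^*\Ss_0$ and to $\nu^*G'$.

\section{Reduction to terminal Fano varieties}\label{sec:red}

\begin{lem}\label{lem:red}
Let $\Ff$ be a foliation on a smooth projective variety $X$, let $H$ be a nef $\QQ$-divisor, and let $\alpha$ be a movable class with $(K_\Ff+H)\cdot\alpha<0$. Then there are a birational map $X\dashrightarrow X'$ and a fibration $X'\to Z'$ with the following properties.
\begin{enumerate}[\rm(i)]
\item A general fiber $P$ is a terminal Fano variety of positive dimension, tangent to $\Ff$.
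\item If a curve $\Sigma'\subset P$ passes through a general point of $X'$, then its strict transform $\Sigma\subset X$ satisfies $H\cdot\Sigma<-K_P\cdot\Sigma'$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\Gg$ as in Theorem~\ref{thm:CP}. The pullback of $\alpha$ to a higher smooth model is movable and is orthogonal to the exceptional divisors. We may therefore assume that $\Gg$ is induced by a fibration $X\to Z$ with $Z$ smooth.

Add a small ample $\QQ$-divisor to $H$ to get an ample $\QQ$-divisor $N$ with $(K_\Gg+N)\cdot\alpha<0$. Then $K_X+N$ is not pseudo-effective over $Z$. Otherwise $K_X+(1+\varepsilon)N$ would be big on the general fiber, and Theorem~\ref{thm:pos} would give $(K_\Gg+(1+\varepsilon)N)\cdot\alpha\ge0$ for all rational $\varepsilon>0$.

Let $B=\frac1mB_0$, where $m\ge2$ is sufficiently divisible and $B_0\in|mN|$ is general. The pair $(X,B)$ is terminal. By~\cite[Corollary~1.3.3]{BCHM10}, some $(K_X+B)$-MMP over $Z$ ends with a Mori fiber space $(X',B')\to Z'$. The divisor $B_0$ is very ample, so it is not contracted. Discrepancies do not decrease, and they increase for contracted divisors. Hence $(X',B')$ and $X'$ are terminal.

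The divisor $-(K_{X'}+B')$ is ample over $Z'$. Since the relative Picard number is one and $B'\ge0$, so is $-K_{X'}$. The fibers over $Z'$ are contained in fibers over $Z$, and (i) follows.

On a common resolution, the pullback of $B'$ minus the pullback of the nef divisor $B$ is effective, by the negativity lemma~\cite[Lemma~3.39]{KM98}. Therefore
\[
H\cdot\Sigma\le B\cdot\Sigma\le B'\cdot\Sigma'<-K_P\cdot\Sigma'.\qedhere
\]
\end{proof}

\section{The degree of a bubble}\label{sec:bubble}

\begin{setup}\label{setup}
Let $Y$ be a terminal Fano variety of dimension $n\ge2$ such that
\[
-K_Y\cdot\Sigma>n\quad\text{for every rational curve $\Sigma$ through a very general point.}
\]
Let $\pi\colon W\to Y$ be a resolution that is an isomorphism over $Y_{\rm reg}$ and whose exceptional locus is a divisor. Put
\[
H=-\pi^*K_Y,\qquad E=K_W+H .
\]
As $Y$ is terminal, $E$ is effective and $W\setminus\Supp E=Y_{\rm reg}$. The divisor $H$ is semiample, and it is positive on every curve not contained in $\Supp E$. Fix a very general point $x\in Y_{\rm reg}$.
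\end{setup}

\begin{lem}\label{lem:key}
In Set-up~\ref{setup}, let $C$ be a smooth projective curve of genus $g$, let $p\in C$, and let $f\colon C\times\Delta\dashrightarrow W$ be a rational map such that
\begin{enumerate}[\rm(i)]
\item $f_t(p)=x$ and $f_t(C)\subset Y_{\rm reg}$ for $t\ne0$;
\item $f_0(C)\not\subset\Supp E$;
\item $f$ is not defined at $(p,0)$.
\end{enumerate}
Then $H\cdot T_p\ge n+1$, and $Y_{\rm reg}$ contains a very free rational curve of $H$-degree $n+1$.
\end{lem}

\begin{proof}
\emph{Attaching teeth.}
Embed $W\subset\PP^m$ with hyperplane class $A$, and put $a=A\cdot f_t$ for $t\neq0$. Choose an integer $c\ge0$ such that $\Oo(1)+cA$ is nef on the bundle $\PP(T_W)$ of rank one quotients. Choose $\beta$ such that every point of $W$ lies on a very free curve of $A$-degree at most $\beta$. Let $k$ be an integer, large in terms of these data and $C$.

Pick distinct points $p_1,\dots,p_k\in C$ such that $f$ is defined at $(p_i,0)$ and $f_0(p_i)\notin\Supp E$. Pick very free maps $r_i\colon\PP^1\to W$ with $r_i(\infty)=f_0(p_i)$ and $A\cdot r_i\le\beta$. Let $\Cc\to\Aa^k$ be the blow-up of $C\times\Aa^k$ along the disjoint subvarieties $\{p_i\}\times\{b_i=0\}$. The fiber $\Cc_b$ is $C$ with a \emph{tooth} $\PP^1$ attached at $p_i$ for each $i$ with $b_i=0$.

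After an \'etale base change of $\Delta$, the $r_i$ deform so as to remain attached at $f_t(p_i)$. This gives a rational map $\Cc_0\times\Delta\dashrightarrow W$ with the same bubbles as $f$. Denote its members by $u_t$, and put $d=-K_W\cdot u_t$ for $t\ne0$. Let $M$ be an irreducible component of the relative morphism scheme $\Mor_{\Aa^k}(\Cc,W\times\Aa^k;p\mapsto x)$ containing the $u_t$ for $t\ne0$. By~\cite[I.2.17, II.1.7]{Kol96},
\begin{equation}\label{eq:dimM}
\dim M\ge d-ng+k .
\end{equation}

\smallskip
\emph{A space of quasi-maps.}
A \emph{quasi-map} over $b\in\Aa^k$ is a pair $(u,\Gamma)$, where $u\colon\Cc_b\to\PP^m$ is a morphism and $\Gamma$ is an effective divisor in the smooth locus of $\Cc_b$ (compare~\cite{CKM14}). Equivalently, it is the line bundle $u^*\Oo(1)\otimes\Oo(\Gamma)$ with $m+1$ sections, up to a common scalar, whose base scheme is $\Gamma$.

Fix a line bundle $\mathcal L$ on $\Cc$ that has the same degree as $u_t^*A$, $t\ne0$, on each component of $\Cc_0$. The quasi-maps whose line bundle differs from $\mathcal L|_{\Cc_b}$ by an element of $\operatorname{Pic}^0(C)$ form a quasi-projective scheme $Q$ over $\Aa^k$.

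Let $e$ be sufficiently divisible, put $E_0=eE$, and let $H_0\in|eH|$ be general. On an open subset of $M$ containing the $u_t$ there is an injective morphism
\[
u\longmapsto\big((u,0),\,u^*E_0,\,u^*H_0\big)\in Q\times_{\Aa^k}\Hilb(\Cc/\Aa^k)\times_{\Aa^k}\Hilb(\Cc/\Aa^k).
\]
Let $\Zz$ be the closure of its image, and write points of $\Zz$ as $\zeta=(b,u,\Gamma,D_E,D_H)$. The $u_t$ converge to a point $\zeta_0\in\Zz$ with $b=0$, $u=u_0$, and $\Gamma=\sum(A\cdot T_z)z$. Replace $\Zz$ by a neighborhood of $\zeta_0$ on which the following open conditions hold:
\begin{enumerate}[(a)]
\item $\Gamma$ is disjoint from the teeth and from $D_E$;
\item $u$ maps no component of $\Cc_b$ into $E_0$ or $H_0$, and on the $i$-th tooth, if present, $u$ is a very free deformation of $r_i$;
\item $\mult_pD_H\le e\,H\cdot T_p$.
\end{enumerate}
They do hold at $\zeta_0$. Condition (a) holds because $D_E$ is supported on the teeth, by (i). Condition (c) follows from~\eqref{eq:limit}, since $f_0(p)\notin H_0$.

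Given $\zeta\in\Zz$, choose an arc in $\Zz$ centered at $\zeta$ whose other points come from $M$. The resulting rational map is undefined exactly at the points $z\in\Supp\Gamma$. Let $T^\zeta_z$ be its bubbles. By~\eqref{eq:limit} and (a) we have $E\cdot T_z^\zeta\le0$. Together with (c), this gives
\begin{equation}\label{eq:bub}
-K_W\cdot T^\zeta_z\;\ge\;H\cdot T^\zeta_z\;\ge\;0,\qquad H\cdot T^\zeta_p\;\le\;H\cdot T_p .
\end{equation}
Formula~\eqref{eq:limit} also shows that $(b,u,\Gamma)$ determines $D_E$ and $D_H$ up to finitely many choices.

\smallskip
\emph{Counting dimensions on the boundary.}
On $\Zz$, the value at $p$ of the $m+1$ sections lies on the line corresponding to $x$. The condition $p\in\Supp\Gamma$ is therefore given locally by one equation. It holds at $\zeta_0$ by (iii). Let $\Dd$ be an irreducible component of this locus through $\zeta_0$, so that $\dim\Dd\ge\dim M-1$.

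Let $I$ be the set of indices $i$ such that $b_i$ vanishes on $\Dd$. For general $\zeta\in\Dd$ put $v=u|_C$, and let $R\subset\Mor(C,W)$ be the closure of the set of these maps. Let $j$ be the number of points of $\Supp\Gamma$ that move when $\zeta$ varies with $v$ fixed.

Once $v$ is given, $\zeta$ depends on these $j$ points, on the $b_i$ with $i\notin I$, and on the maps from the teeth indexed by $I$. Each of the latter is free and has a prescribed value at the node. Hence
\begin{equation}\label{eq:dimD}
\dim\Dd\le\dim R+j+(k-|I|)+\sum_{i\in I}(-K_W\cdot r_i).
\end{equation}

If $z$ is one of the $j$ moving points, then $z\ne p$, and $v(z)\notin\Supp E$ because $v^{-1}(\Supp E)$ is finite. Thus $H\cdot T_z^\zeta>0$, and by~\eqref{eq:bub} the integer $-K_W\cdot T^\zeta_z$ is at least $1$. It follows that
\[
d\;\ge\;-K_W\cdot v+\sum_{i\in I}(-K_W\cdot r_i)+(-K_W\cdot T_p^\zeta)+j .
\]
Combining this with~\eqref{eq:dimM}, \eqref{eq:dimD}, and $\chi(v^*T_W)=-K_W\cdot v+n(1-g)$, we obtain
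\begin{equation}\label{eq:key}
-K_W\cdot T^\zeta_p+|I|+\big(\chi(v^*T_W)-\dim R\big)\;\le\;n+1 .
\end{equation}

\smallskip
\emph{The map $v$ is unobstructed.}
By the choice of $\mathcal L$,
\begin{equation}\label{eq:degv}
A\cdot v\le a+\sum_{i\notin I}A\cdot r_i .
\end{equation}
Suppose that $k-|I|<2g+ca$. Then $A\cdot v$ is bounded independently of $k$, and hence so is $\dim R-\chi(v^*T_W)$. Now~\eqref{eq:key} bounds $|I|$, and therefore $k$. As $k$ is large, we conclude that $k-|I|\ge2g+ca$.

We claim that $H^1(C,v^*T_W(-p))=0$ for general $\zeta\in\Dd$. If not, then by Serre duality $v^*T_W$ has a line bundle quotient of degree at most $2g-1$. Take an arc in $\Dd$ centered at $\zeta_0$ and passing through a general point. After a base change, these quotients lift the maps $v$ along the punctured arc to a family of maps $C\to\PP(T_W)$ of $\Oo(1)$-degree at most $2g-1$.

Along the arc, $C$ specializes to the union of $C$ and the teeth with $i\notin I$. So the limit cycle in $\PP(T_W)$ contains a lift of $r_i$ for each $i\notin I$. Each such lift has $\Oo(1)$-degree at least $1$, since $r_i$ is very free. The rest of the cycle has $A$-degree at most $a$ by~\eqref{eq:degv}, hence $\Oo(1)$-degree at least $-ca$. This gives $2g-1\ge k-|I|-ca\ge2g$, which is absurd. The claim follows.

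\smallskip
\emph{Conclusion.}
By the claim, $\Mor(C,W)$ is smooth of dimension $\chi(v^*T_W)$ at $v$, and evaluation at $p$ is smooth there. In particular the bracket in~\eqref{eq:key} is nonnegative.

The bubble $T_p^\zeta$ contains a rational curve through $x$. By~\eqref{eq:bub}, the integer $-K_W\cdot T_p^\zeta$ is thus greater than $n$. So~\eqref{eq:key} forces
\[
\dim R=\chi(v^*T_W)\qquad\text{and}\qquad H\cdot T_p^\zeta\le-K_W\cdot T_p^\zeta=n+1 .
\]
Hence $R$ is a component of $\Mor(C,W)$, and we may choose $\zeta$ so that $y=v(p)$ is very general with respect to $x$.

The bubble $T_p^\zeta$ contains both $x$ and $y$. A component through either point has $H$-degree greater than $n$, and $2n\ge n+1$. So a single component $\Sigma$ passes through both points. It is very free, whence
\[
n+1\le-K_W\cdot\Sigma=H\cdot\Sigma-E\cdot\Sigma\le H\cdot T_p^\zeta-E\cdot\Sigma\le n+1-E\cdot\Sigma .
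\]
Since $\Sigma\not\subset\Supp E$, we get $E\cdot\Sigma=0$. Thus $\Sigma\subset Y_{\rm reg}$ and $H\cdot\Sigma=n+1$. Finally, $H\cdot T_p\ge H\cdot T_p^\zeta\ge n+1$ by~\eqref{eq:bub}.
\end{proof}

\section{A characterization of projective space}\label{sec:Pn}

\begin{thm}\label{thm:Pn}
Let $Y$ be a terminal Fano variety of dimension $n\ge1$. If $-K_Y\cdot\Sigma>n$ for every rational curve $\Sigma$ through a very general point, then $Y\simeq\PP^n$.
\end{thm}

The case $n=1$ is clear, so we work in Set-up~\ref{setup}. In this section, degrees are anticanonical degrees on $Y$.

\subsection{Curves of degree \texorpdfstring{$n+1$}{n+1}}

\begin{lem}\label{lem:lines}
The smooth locus $Y_{\rm reg}$ contains a very free rational curve of degree $n+1$.
\end{lem}

\begin{proof}
It suffices to construct a family as in Lemma~\ref{lem:key}. Let $C\subset Y_{\rm reg}$ be a general complete-intersection curve of large degree, and let $g$ be its genus. Then $T_Y|_C$ is ample. Otherwise, by~\cite[Theorem~3.1]{LSJ26}, the positive part of the Harder--Narasimhan filtration of $T_Y$ would be a foliation $\Gg$ of rank at most $n-1$ with $-K_\Gg\cdot C\ge-K_Y\cdot C$. By~\cite[Theorem~1.1]{LSJ26}, $Y$ would then be covered by rational curves of degree at most $n$.

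Spread $C\subset Y_{\rm reg}$ out over a finitely generated subring of $\mathbb C$. Choose a closed point at which the reduction is smooth and $T_Y|_C$ is still ample. Compose the reduced inclusion with the $q$-power Frobenius endomorphism of the reduced curve, where $q$ is a power of the order of the residue field.

By ampleness there is $\varepsilon>0$, independent of $q$, such that all line bundle quotients of the pulled-back tangent bundle have degree at least $\varepsilon q$. For $q\gg0$, its twist by $\Oo(-z)$ therefore has no $H^1$, for every point $z$. The relative morphism scheme is then smooth over the base at this map, so the map lifts to characteristic zero. We obtain morphisms $f\colon C\to Y_{\rm reg}$ of arbitrarily large degree $d$ with $H^1(C,f^*T_Y(-z))=0$ for all $z\in C$.

Put $k=\lfloor(d-1)/n\rfloor+1-g$ and choose distinct points $p_1,\dots,p_k\in C$. Each evaluation map is smooth at $f$. After deforming $f$, we may thus assume that every $x_i=f(p_i)$ is very general, and we take $x=x_1$. The space of maps $C\to Y_{\rm reg}$ sending each $p_i$ to $x_i$ has dimension at least $d+n(1-g)-nk\ge1$ at $f$.

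Compactify a curve in this space to get $f\colon C\times\Delta\dashrightarrow W$ with $\Delta$ smooth and projective. By the rigidity lemma, $f$ is undefined at some point $(p_1,0)$. Suppose that $f_0(C)\subset\Supp E$. Then $f_0(p_i)\ne x_i$ for every $i$, so there is a bubble at each $p_i$, passing through $x_i$. Let $\ell$ be the least degree of a rational curve through a very general point; it exists because $K_Y$ is $\QQ$-Cartier, and $\ell>n$. Then $d\ge k\ell\ge(d/n-g)\ell$, which is false for $d\gg0$. Hence $f_0(C)\not\subset\Supp E$, and Lemma~\ref{lem:key} applies.
\end{proof}

\begin{rem}
Xu~\cite{Xu26} has recently proved that the smooth locus of a klt Fano variety contains a free rational curve. Rescaling the parameter of such a curve also gives a family as in Lemma~\ref{lem:key}. The proof above does not use this result.
\end{rem}

\subsection{Unsplitness}

Consider the pointed very free maps $(\PP^1,p)\to(Y_{\rm reg},x)$ of degree $n+1$, up to isomorphism. They exist by Lemma~\ref{lem:lines}, because $x$ is very general. Let $V^\circ$ be an irreducible component of their parameter space. It has dimension $n-1$, and its members cover a dense subset of $Y$. Let $\overline V$ be its closure in the space of one-pointed stable maps of genus zero to $Y$.

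\begin{lem}\label{lem:unsplit}
Every member of $\overline V$ has irreducible source.
\end{lem}

\begin{proof}
Choose a generically finite surjection $V\to\overline V$ with $V$ smooth and projective, such that $V$ carries the corresponding family $\rho\colon\Uu\to V$. Let $\sigma\subset\Uu$ be the marked section and $\ev\colon\Uu\to Y$ the evaluation map. Then $\Uu$ is normal, $\ev$ is generically finite, and $\ev(\sigma)=x$. Put
\[
\psi=-\sigma|_\sigma,\qquad h=\sigma+\rho^*\psi,\qquad N=-\ev^*K_Y .
\]

We first check that $\psi$ is nef. Pull the family back to a smooth complete curve, and let $S$ be a resolution of the component containing $\sigma$. After a base change, $S$ has two distinct sections $s_1,s_2$ disjoint from $\sigma$. If $\ev$ contracts the general fiber of $S$, they are given by nodes, by stability. Otherwise they lie in the preimages of general hyperplane sections of $Y$. Contract all fiber components that miss $\sigma$. On the resulting $\PP^1$-bundle we have $-\sigma^2=s_1\cdot s_2\ge0$. So $\psi$ is nef. Since $h|_\sigma=0$, the divisor $h$ is nef too.

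Let $\Uu^\circ\subset\Uu$ be the open set of smooth points of fibers that lie on the marked component. It is smooth over $V$ with irreducible fibers, so its vertical divisors are pulled back from $V$. The divisor $(n+1)h-N$ is $\QQ$-linearly trivial on the generic fiber and on $\sigma$. Consequently
\[
(n+1)h-N\sim_\QQ\Theta
\]
for a vertical $\QQ$-Cartier divisor $\Theta$ supported outside $\Uu^\circ$.

Suppose that $\ev$ is generically finite on some component of $\Theta$. This component maps onto a divisor of $Y$. Hence some fiber of $\rho$ has an unmarked component $C'$ such that $\ev(C')$ is a curve meeting $Y_{\rm reg}$. Restrict the family to an arc centered at this fiber whose other points map to $V^\circ$. Resolve the total space and contract all components of the central fiber except $C'$, which has multiplicity one. We obtain $\PP^1\times\Delta$, and we may take $\sigma$ to be $\{p\}\times\Delta$.

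The induced map $f\colon\PP^1\times\Delta\dashrightarrow W$ satisfies conditions (i) and (ii) of Lemma~\ref{lem:key}. The tree contracted to $(p,0)$ contains the marked component, and by stability $\ev$ is not constant on this tree. So (iii) holds as well. But $H\cdot T_p\le n+1-N\cdot C'<n+1$, contradicting Lemma~\ref{lem:key}.

Therefore $\Theta$ is exceptional for the birational part of the Stein factorization of $\ev$. It is nef relative to that morphism, because $h$ is nef. By the negativity lemma, $-\Theta\ge0$. The marked component $C_0$ of any fiber is not contained in $\Supp\Theta$, so
\[
N\cdot C_0=n+1-\Theta\cdot C_0\ge n+1 .
\]
All other components of the fiber are thus contracted by $\ev$. By stability there are none.
\end{proof}

\subsection{The cone over the family}

The next lemma is a form of a result of~\cite{CMSB02}, and its normal bundle computation goes back to Miyaoka (see~\cite{Keb02}). We include a proof adapted to our situation.

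\begin{lem}\label{lem:quot}
There is a finite subgroup $G\subset\operatorname{PGL}_{n+1}$ such that $Y\simeq\PP^n/G$ and the quotient map is \'etale in codimension one.
\end{lem}

\begin{proof}
Every member of $\overline V$ is birational onto its image, since otherwise the image would have degree at most $(n+1)/2\le n$. So the members have no automorphisms, and only finitely many of them have a given image. We now let $V$ be the normalization of $\overline V$. It carries a $\PP^1$-bundle $\rho\colon\Uu\to V$, and we define $\sigma,\ev,\psi,h,N$ as before. Then $N\sim_\QQ(n+1)h$.

The preimage of a general hyperplane section of $Y$ is disjoint from $\sigma$. Its fiberwise barycenter in the affine bundle $\Uu\setminus\sigma$ is a section $\sigma'$. Hence $\Uu\simeq\PP(\Oo\oplus\Oo(\psi))$ and $N|_{\sigma'}\sim_\QQ(n+1)\psi$, so $\psi$ is semiample. If $\psi$ had degree zero on a curve, then $N^2=0$ on the ruled surface over that curve, and infinitely many members would have the same image. Thus $\psi$ is ample. It follows that $\ev$ factors as
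\[
\Uu\longrightarrow\Kk\stackrel{\iota}{\longrightarrow}Y,
\]
where $\Kk$ is the normal projective cone over $(V,\psi)$, the first map contracts $\sigma$ to the vertex $o$, and $\iota$ is finite.

We show that $\iota$ has local degree one at $o$. Let $f\colon\PP^1\to\Sigma\subset Y_{\rm reg}$ be a general member of the family. Then $\iota$ is \'etale over a general point of $\Sigma$. Since $x$ is very general and $f$ is birational, $f^{-1}(x)$ is one point, so exactly one fiber of $\rho$ maps onto $\Sigma$. The bundle $f^*T_Y$ is ample of degree $n+1$, so $f$ is an immersion with normal bundle $N_f\simeq\Oo(1)^{\oplus(n-1)}$.

Let $D$ be the normalization of a curve in $\Uu$ that maps onto $\Sigma$ and is not a fiber. On $S=\Uu\times_VD$ we have sections $\sigma$ and $D$. Put $\epsilon=-\sigma^2$ and $\delta=\sigma\cdot D\ge0$. Then
\[
D^2=\epsilon+2\delta,\qquad h\cdot D=\epsilon+\delta .
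\]
The induced map $\gamma\colon D\to\PP^1$ to the normalization of $\Sigma$ has degree $N\cdot D/(n+1)=\epsilon+\delta$. The map $S\to Y$ is an immersion at a general point of $D$, so its differential gives a nonzero homomorphism $N_{D/S}\to\gamma^*N_f$. Hence $\epsilon+2\delta\le\epsilon+\delta$, that is, $\delta=0$.

So the only curve in $\iota^{-1}(\Sigma)$ through $o$ is the ruling given by $f$, and this ruling maps birationally onto $\Sigma$. A general point of $\Sigma$ close to $x$ therefore has exactly one preimage close to $o$, and $\iota$ is \'etale there. Thus the local degree is one. As $Y$ is smooth at $x$, the cone $\Kk$ is smooth at $o$.

The affine cone over $(V,\psi)$ is then an affine space on which $\mathbb G_m$ acts linearly with positive weights. The action is free away from the vertex, so all weights equal $1$. Hence $\Kk\simeq\PP^n$, with hyperplane class $h$. Now $\iota^*K_Y\equiv K_{\PP^n}$, so $\iota$ has no ramification divisor. By purity, $\iota$ is \'etale over $Y_{\rm reg}$. The open set $\iota^{-1}(Y_{\rm reg})$ is simply connected, because its complement has codimension at least two. So $\iota$ is Galois.
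\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pn}]
Suppose that the group $G$ of Lemma~\ref{lem:quot} has an element of prime order $m$. Write it as $\operatorname{diag}(\omega^{w_0},\dots,\omega^{w_n})$, with $\omega$ a primitive $m$-th root of unity. The residues of the $w_i$ leave a gap of length at least $m/(n+1)$ in $\mathbb R/m\mathbb Z$. After rescaling the matrix, we may thus assume that
\[
0=\min w_i<\max w_i=:w\le\frac{mn}{n+1}.
\]
For a very general point $[y_0:\dots:y_n]$, the map $\tau\mapsto[\tau^{w_0}y_0:\dots:\tau^{w_n}y_n]$ pulls $\Oo(1)$ back to $\Oo(w)$. Its composite with $\PP^n\to Y$ factors through $\tau\mapsto\tau^m$. This gives a rational curve through a very general point of $Y$ of degree at most $(n+1)w/m\le n$, a contradiction. Hence $G$ is trivial.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
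The curve $C$ lies in $X_{\rm reg}$. On a resolution that is an isomorphism over $X_{\rm reg}$, it defines a movable class with the same value of $\lambda$. A general $C$ meets any given dense open set. So it suffices to treat a movable class $\alpha$ on a smooth $X$.

Assume that (1) fails. Since rational curves form countably many families, every tangent rational curve through a very general point has $H$-degree greater than $r\lambda$. Choose a rational number $\lambda'>\lambda$ such that neither $(r\lambda,r\lambda']$ nor $((r+1)\lambda,(r+1)\lambda']$ contains an integer. Then $(K_\Ff+H/\lambda')\cdot\alpha<0$. Apply Lemma~\ref{lem:red} to $H/\lambda'$. Let $P$ be a very general fiber of $X'\to Z'$, and put $s=\dim P\le r$.

Let $\Sigma'\subset P$ be a rational curve through a very general point, with strict transform $\Sigma\subset X$. As $H\cdot\Sigma$ is an integer greater than $r\lambda$,
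\begin{equation}\label{eq:final}
r\lambda'<H\cdot\Sigma<\lambda'\,(-K_P\cdot\Sigma').
\end{equation}
Thus $-K_P\cdot\Sigma'>r\ge s$, and Theorem~\ref{thm:Pn} gives $P\simeq\PP^s$.

Now let $\Sigma'$ be a line. Then~\eqref{eq:final} gives $s+1>r$, so $s=r$ and $X'\to Z'$ induces $\Ff$. A very general fiber is $\PP^r$, hence so is the geometric generic fiber, and hence so is a general fiber. Finally, \eqref{eq:final} gives $H\cdot\Sigma<(r+1)\lambda'$, so $H\cdot\Sigma\le(r+1)\lambda$. This is alternative (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
Assume that every tangent rational curve through a very general point has $-K_\Ff\cdot\Sigma>r$. Then alternative (2) of Theorem~\ref{thm:main} holds for a Cartier multiple of $-K_\Ff$.

Choose a log resolution $\mu\colon Y\to X$ dominating $X'$, on which the induced foliation $\Ff_Y$ is given by a fibration $\varphi\colon Y\to Z$ with $Z$ smooth. Put $H=-\mu^*K_\Ff$. A very general fiber $L$ has a birational morphism $q\colon L\to\PP^r$; let $F_i$ be its exceptional prime divisors. Let $\Lambda\subset L$ be the preimage of a very general line, and put $\delta=H\cdot\Lambda$. Then $r<\delta\le r+1$.

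The divisor $K_{\Ff_Y}+H$ is $\mu$-exceptional and has degree $\delta-(r+1)$ on $\Lambda$. If $\delta<r+1$, some $\mu$-exceptional prime divisor $S$ therefore satisfies $S\cdot\Lambda\ge1$, and we put $c=(r+1-\delta)/(S\cdot\Lambda)<1$. If $\delta=r+1$, we put $cS=0$. In both cases $(Y,cS)$ is klt. We claim that
\begin{equation}\label{eq:term}
K_L+(H+cS)|_L\sim_\QQ\sum c_iF_i\qquad\text{with all }c_i>0 .
\end{equation}

For each $i$, choose a point $y_i\in q(F_i)$ and a very general line through $y_i$. Away from $y_i$, this line lies in the open set over which $q$ is an isomorphism. Its strict transform has $H$-degree greater than $r$. Let $H_L$ be $1/e$ times a general member of the free linear system $|eH|_L|$, for $e$ sufficiently divisible. Then $H_L$ misses the point over $y_i$ on that strict transform. So $q_*H_L$, which has degree $\delta$, meets the line with total multiplicity greater than $r$ away from $y_i$. Hence $\mult_{y_i}q_*H_L<\delta-r$.

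The effective divisor $q_*(cS|_L)$ has degree $r+1-\delta$. Consequently $D=q_*(H_L+cS|_L)$ has degree $r+1$ and multiplicity less than $1$ at each $y_i$. This implies that $F_i$ has positive discrepancy with respect to $(\PP^r,D)$: apply~\cite[3.14.1]{Kol97} near $y_i$ to a slightly larger multiple of $D$. Since $K_{\PP^r}+D\sim_\QQ0$, the claim~\eqref{eq:term} follows.

Let $C\subset X$ be a general complete-intersection curve, viewed on $Y$. A prime divisor of $Y$ has degree zero on $C$ if it is $\mu$-exceptional, and positive degree otherwise. In particular
\begin{equation}\label{eq:zero}
(K_{\Ff_Y}+H+cS)\cdot C=0 .
\end{equation}

Suppose that $\dim Z>0$. As $H$ is big, we can write $H\sim_\QQ A+\varphi^*A_Z+N$ with $A$ and $A_Z$ ample $\QQ$-divisors and $N\ge0$. For small rational $\eta>0$, take a general effective representative $A_\eta$ of the ample class $(1-\eta)H+\eta A$. Then $B=cS+\eta N+A_\eta$ is a klt boundary, and $B\sim_\QQ H+cS-\eta\varphi^*A_Z$. By~\eqref{eq:term} and Theorem~\ref{thm:pos}, the divisor $K_{\Ff_Y}+B$ is pseudo-effective. By~\eqref{eq:zero} it is negative on $C$, a contradiction.

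So $Z$ is a point, $r=n$, $\Ff=T_X$, and $L=Y$. By~\eqref{eq:term} and~\eqref{eq:zero}, every $F_i$ is $\mu$-exceptional. Thus $\PP^n\dashrightarrow X$ is a birational contraction. It contracts no divisor, because every prime divisor on $\PP^n$ is very ample. It is therefore an isomorphism in codimension one, and it identifies the anticanonical rings of the two varieties. Both are Fano, so $X\simeq\PP^n$.
\end{proof}

\end{document}
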